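\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}

\title{Shortest Manhattan Networks in the Plane: A Polynomial-Time Approximation Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ points in the plane, consider networks of horizontal and vertical segments in which every pair of points is joined by a route of length equal to their $\ell_1$ distance. Finding the shortest such network is strongly NP-hard, and the best established approximation ratio has been $2$ since 2005. We show that for each fixed $\eps>0$ the ratio $1+\eps$ can be attained in polynomial time. The proof starts from the observation, used by Aldous and Lando for Euclidean networks, that routes grown greedily from two points can be forced to cross.
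\end{abstract}

\section{Introduction}

The \emph{minimum Manhattan network} problem \cite{GLN} asks for the cheapest way to connect $n$ cities in the plane with no detours at all, when roads must be horizontal or vertical. A network is a finite union of such roads, and a route may turn wherever two roads meet. A route is \emph{monotone} if both coordinates vary monotonically along it. A network is \emph{Manhattan} if each pair of cities is joined by a monotone route, that is, if it has stretch $1$ in the $\ell_1$ metric. Write $\OPT$ for the least length of a Manhattan network on the given cities.

Whether $\OPT$ can be approximated arbitrarily well in polynomial time is a long-standing question \cite{GLN,CGS}. We answer it.

\begin{Theorem}\label{T}
For each fixed $\eps>0$ there is a deterministic polynomial-time algorithm which, given cities with rational coordinates, constructs a Manhattan network of length at most $(1+\eps)\OPT$.
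\end{Theorem}

No general position assumption is made. The exponent in the running time grows very quickly as $\eps\downarrow0$, so the algorithm is not a practical one.

Our starting point is an idea of Aldous and Lando \cite[section 6]{AL}. If every city has a road into every cone, then routes grown from two cities towards each other must cross, so a local condition controls all pairs of cities. In one case their argument rotates the cones. Our cones are the four quadrants, which cannot be rotated, and we handle that case by prescribing routes for $O(n)$ special pairs, called \emph{links}. We also use two other devices from \cite{AL}: building the boundary of a square in order to separate its inside from its outside, and measuring network length by counting intersections with lines.

The local condition suits dynamic programming. The links do not, because each carries a binary choice along its whole length, and many links may cross one square. We show that where many links matter, they interact like the rows and columns of a dense matrix, so that their choices can be found by sampling. The argument runs as follows.

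\begin{itemize}
\item Reduce the problem to links and a local condition (section \ref{s:local}).
\item Put an optimal network into a normal form (section \ref{s:normal}).
\item Bound the total size of squares in which cities are crowded (section \ref{s:crowd}).
\item Decide which links to handle by dynamic programming and which by sampling (section \ref{s:sort}).
\item Split the problem into subproblems, at small cost (section \ref{s:split}).
\item Carry out the sampling (section \ref{s:labels}).
\end{itemize}

\subsection{What was known before?}

Gudmundsson, Levcopoulos and Narasimhan \cite{GLN} introduced the problem and obtained ratio $4$. After work of Kato, Imai and Asano \cite{KIA} and a ratio $3$ algorithm of Benkert et al.\ \cite{BWWS}, ratio $2$ was proved by Chepoi, Nouioua and Vax\`es \cite{CNV}. Guo, Sun and Zhu \cite{GSZ} attain it in time $O(n\log n)$. Ratio $1.5$ was announced in \cite{SU}, but that proof has been disputed \cite{FS}. We know of no earlier approximation scheme, even a quasi-polynomial one.

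Chin, Guo and Sun \cite{CGS} proved strong NP-hardness, so the running time in Theorem \ref{T} cannot also be polynomial in $1/\eps$ unless P$\,=\,$NP. In three dimensions there is no approximation scheme unless P$\,=\,$NP \cite{MSU}.

Several of our ingredients are borrowed. Links are essentially the ``strips'' of \cite{KIA,BWWS,CNV}, and Proposition \ref{P:local} is a variant of the strip--staircase decomposition used there. The shifted dissection and the patching argument are Arora's \cite{Arora}; Lu and Ruan \cite{LR} gave a scheme of this kind for the single-source problem. Discarding one residue class is the shifting technique \cite{HM,Baker}, and exhaustive sampling is from \cite{AKK,FdlV}. The new part is the decomposition which lets these methods work together.

\subsection{Conventions}

Take $\eps=1/m$, with $m$ a large power of $2$. Constants in $O(\cdot)$ are absolute, and those in $O_\eps(\cdot)$ depend only on $\eps$. A length is \emph{negligible} if it is $O(\eps)\OPT$. It suffices to exceed $\OPT$ by a negligible amount. Definitions and statements made for ``horizontal'' or ``south-west'' apply equally to the other directions.

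Some optimal network lies on the horizontal and vertical lines through the cities \cite{GLN}. This grid has at most $2n^2$ edges. Let $W\le\OPT$ be the longer side of the bounding box, and put $\gamma=\eps W/n^2$. Round each \emph{gap} between consecutive distinct coordinates up to a multiple of $\gamma$. This increases $\OPT$ negligibly, and shrinking the gaps back preserves monotone routes without increasing length. So after scaling we may suppose that the cities lie in $\{0,\dots,N-1\}^2$, with $N=O(n^2/\eps)$ a power of $2$. Fix an optimal network $\NN^*$ on the lines through the cities. From now on an \emph{edge} is a unit edge of $\mathbb Z^2$.

Choose $(i,j)$ uniformly from $\{0,\dots,N-1\}^2$. The \emph{root} is the square of side $2N$ with lower left corner $(-i-\frac12,-j-\frac12)$. Repeated halving defines \emph{dyadic} squares and intervals, down to side $1$. The side of a dyadic square $C$ is written $S$. Two error terms below are negligible in expectation over $(i,j)$. The algorithm tries every $(i,j)$ and keeps its shortest output.

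\section{A road into every quadrant}\label{s:local}

A horizontal \emph{level} is a horizontal line containing a city. Its \emph{forced segment} runs from its leftmost to its rightmost city, and may be a single point. Every Manhattan network contains the forced segments.

Suppose the forced segments of two consecutive levels have disjoint $x$-projections. Then their two nearest endpoints form a horizontal \emph{link}. The bounding box of a link contains no other city. A pair which is both a horizontal and a vertical link counts as two links.

Once a monotone route has been chosen for each link, we call these routes and the forced segments \emph{tracks}. A track is \emph{rising} if it is a forced segment or runs from south-west to north-east.

Let $Q$ be a closed quadrant with apex at a city $t$. Call $(t,Q)$ a \emph{request} if $Q$ contains another city, but there is no such city on the boundary of $Q$ and no link joins $t$ to a city in $Q$. A point $z$ is a south-west \emph{outlet} if there is a city at $z$, due west of $z$ or due south of $z$.

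\begin{Proposition}\label{P:local}
Suppose a network contains the forced segments and a monotone route for each link. Suppose that for each request $(t,Q)$ it contains a monotone route from $t$, in the direction of $Q$, to an outlet for that direction other than $t$. Then the network is Manhattan.
\end{Proposition}

We need two lemmas. Write $(x_t,y_t)$ for the position of $t$.

\begin{Lemma}\label{L:span}
Let $s,t$ be cities with $x_s<x_t$ and $y_s\le y_t$, with no city in $(x_s,x_t)\times[y_s,y_t]$. Then some rising horizontal track lies in the band $y_s\le y\le y_t$ and has $x$-projection containing $[x_s,x_t]$.
\end{Lemma}

\noindent{\bf Proof.}
Take the lowest level in the band having a city with $x\ge x_t$. If it also has a city with $x\le x_s$, use its forced segment. Otherwise the preceding level is in the band and has all its cities in $x\le x_s$, so the two levels define a link. \qed

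\medskip
For a south-west request $(t,Q)$, let $a$ be the rightmost of the highest cities in $Q\setminus\{t\}$, and let $b$ be the highest of the rightmost ones. Put $R_t=[x_b,x_t]\times[y_a,y_t]$.

\begin{Lemma}\label{L:box}
A monotone path in $R_t$ from $t$ to the bottom or left side meets a rising track at a point other than $t$.
\end{Lemma}

\noindent{\bf Proof.}
Since $x_a\le x_b$, Lemma \ref{L:span} applied to $a,t$ gives a rising track crossing $R_t$ from left to right. It meets every path from $t$ to the bottom side. It avoids $t$, by the definition of a request. The left side is symmetric. \qed

\paragraph{Proof of Proposition \ref{P:local}.}
A south-west outlet in $Q\setminus\{t\}$ has $y\le y_a$ or $x\le x_b$. So the route for a request meets a rising track, and can follow that track south-west to a city. Hence, request or not, whenever a quadrant at a city contains another city, there is a monotone route to some such city.

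By induction on the number of cities in their bounding box, it is enough to connect pairs $s,t$ whose box contains no other city. We may assume $x_s<x_t$ and $y_s<y_t$. Grow a route north-east from $s$ until it reaches the top or right side of the box. Grow another south-west from $t$ until it reaches the bottom or left side. If they meet we are done.

Otherwise, up to symmetry, the first reaches the top and the second reaches the bottom. The track of Lemma \ref{L:span} then meets the first and afterwards the second. Switching at these two points gives a monotone route from $s$ to $t$. \qed

\section{Bundles of links and a normal form}\label{s:normal}

A \emph{standard} route for a horizontal link runs along one level, crosses the gap by a vertical \emph{jog} at an integer abscissa, and continues along the other level. Fix a standard route in $\NN^*$ for each link. The \emph{weight} of a link is the length of its route. A horizontal edge lies on the routes of at most two horizontal links and one vertical link, so the total weight is at most $3\,\OPT$.

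To \emph{discard} a link means to build an arbitrary route for it and pay for that separately. We may discard any family of negligible weight. Begin by numbering the gaps between horizontal levels and discarding the links in the lightest residue class modulo $m$.

Group the remaining horizontal links into \emph{bundles}, the connected classes under sharing an endpoint. A bundle uses at most $m$ levels. Standard routes from different horizontal bundles share no edge. If a bundle has bounding box $X\times Y$, its \emph{length} is $L=|X|$ and its \emph{width} is $g=|Y|$. We will often use the fact that
\begin{equation}\label{disjoint}
\mbox{the intervals $Y$ of different horizontal bundles have disjoint interiors.}
\end{equation}
The \emph{scale} $G$ of a bundle is the power of $2$ with $g/\eps\le G<2g/\eps$. The bundle is \emph{thin} if $L\ge G$, and otherwise \emph{fat}. A thin bundle has weight between $L$ and $2mL$.

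A link in a thin horizontal bundle is an \emph{anchor} if its horizontal extent is at least $\eps^2L$ and, possibly after reflecting in the axes, it has a lower right endpoint $t$ such that
\begin{equation}\label{anchor}
(-\infty,x_t)\times(y_t-\eps^2L,\,y_t] \mbox{ contains no city.}
\end{equation}
The horizontal side of its box through $t$ is then an \emph{anchored side}, and its bundle is \emph{anchored}.

\begin{Lemma}\label{L:anchor}
Fix a square of side $S$, and consider only bundles with $L\ge\eps S$. The square meets $O(m^6)$ anchored sides. For each $\ell$, it meets the boxes of $O(m^6)$ anchored bundles with $\ell\le L<2\ell$.
\end{Lemma}

\noindent{\bf Proof.}
Treat each reflection separately. Below each anchored side attach an open rectangle of height $\eps^2L$. These rectangles are disjoint: if two overlapped, the upper left endpoint of the lower link would violate (\ref{anchor}) for the upper link.

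For the first claim, each relevant rectangle contains a square of side $\eps^3S$ within distance $S$ of the given square. For the second, each contains a square of side $\eps^2\ell$, and these lie in a region of diameter $O(\ell/\eps)$. Now compare areas. \qed

\medskip
A south-west \emph{access system} is a set of edges, directed south or west, such that each city with a south-west request has an outgoing edge, and the head of each edge is an outlet or has an outgoing edge. It supplies the routes that Proposition \ref{P:local} needs for these requests. It is \emph{light} if at most $m+2$ of its edges cross any side of any dyadic square.

\begin{Proposition}\label{P:normal}
There are light access systems for the four directions, and an exceptional set of negligible expected length, with the following properties. Every non-exceptional point of the systems lies in $\NN^*$. If such a point lies on a horizontal part of a route of a thin horizontal bundle $B$, then it lies on the jog of some link, or on an anchored side of $B$, or within sup-norm distance $2G$ of a city, where $G$ is the scale of $B$.
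\end{Proposition}

\noindent{\bf Proof.}
The exceptional set consists of the routes of links discarded so far, the routes of links of extent less than $\eps^2L$ in thin bundles, and all segments added below.

\emph{Reaching a track.} For each south-west request $(t,Q)$, follow a monotone route in $\NN^*$ from $t$ towards $a$. Stop at the first point other than $t$ on a rising track. This path uses no edge of a rising track, and by Lemma \ref{L:box} its horizontal edges have heights in $(y_a,y_t]$.

Suppose one of these edges is on the route of a horizontal link $w$. Then $w$ is not rising, and its upper endpoint has $x<x_t$ and $y>y_a$, hence $y>y_t$. So the edge is at height $y_t$, and $t$ is the lower right endpoint of $w$. This conflicts with the Proposition only if $w$ is in a thin bundle, has extent at least $\eps^2L$, and fails (\ref{anchor}). In that case $y_t-y_a<\eps^2L$, and we replace the whole path by a new vertical segment from $t$ to the outlet $(x_t,y_a)$. These segments have total length $O(\eps L)$ per bundle. Treat vertical links symmetrically.

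Make the other paths coalesce by keeping one outgoing edge at each vertex, and follow these edges from each requesting city until they first reach a rising track. We obtain edge-disjoint trees. Each contains a city and has a single endpoint $z$ on a rising track.

\emph{Reaching an outlet.} If $z$ is on a forced segment it is an outlet. Otherwise say it is on the route of a rising horizontal link. Every point on the lower side of that link's box is an outlet. If the link is discarded or in a fat bundle, follow its route to that side. For a thin bundle there are two cases.
\begin{itemize}
\item If no city is within distance $G$ of $z$, add a vertical segment from $z$ to the lower side. Its length is at most $g\le\eps G$, which is at most $\eps$ times the length of the tree.
\item Otherwise follow the route until it reaches the lower side or an abscissa divisible by $G$, and add a vertical segment to the lower side. The union of these segments has length at most $(L/G+1)g\le2\eps L$ per bundle.
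\end{itemize}
We now have access systems of length $O(\OPT)$, independent of the random shift, with every required property except lightness.

\emph{Patching.} Fix a vertical line with half-integer abscissa. Examine the sides of dyadic squares lying on it, in increasing order of size. If more than $m$ original edges of the south-west system still cross a side, delete all but the lowest, and add a southward path through their tails.

Imagine first that all dyadic intervals of the line are examined. Each patch deletes at least $m$ edges, so $k$ crossings give at most $k/m$ patches, and these depend only on the vertical shift. A patch on an interval of size $2^j$ costs at most $2^j$. It is actually made with probability at most $2^{-j}$ over the horizontal shift. So the expected cost is at most $k/m$. Do this for every vertical and horizontal line. The total expected cost is negligible.

Every tail of an original edge still has an outgoing edge, and every added path ends at such a tail, so we still have an access system. A vertical patch can cross only horizontal sides smaller than its own interval. These do not straddle its line, so it crosses them at their first or last lattice position. Thus each side gains at most two crossings. \qed

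\section{Crowded squares, via intersections with lines}\label{s:crowd}

Put $\delta=\eps^3/5$ and $D=m^{12}$, and let $d$ be $D$ or $D^2$. For a dyadic square $C$ with $S\ge d$, let $C^*$ be the concentric square of side $3S$. Cut the plane into vertical dyadic \emph{slabs} of width $S/d$.

Call $C$ horizontally \emph{$d$-crowded} if the cities in $C^*$ occupy at least $\delta d$ slabs. A crowded square is \emph{$d$-exposed} if at least $\delta d/2$ of these slabs have their highest or lowest city in $C^*$. Otherwise it is \emph{$d$-buried}, and then at least $\delta d/2$ of these slabs contain both a city above $C^*$ and a city below $C^*$.

\begin{Proposition}\label{P:crowd}
A column of equal dyadic squares contains at most $36/\delta$ horizontally $d$-exposed squares. The sides of all horizontally $d$-buried squares, of all sizes, satisfy
\[ \sum S\ \le\ \frac{36\log_2d}{\delta d}\,\OPT . \]
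\end{Proposition}

\noindent{\bf Proof.}
One column involves $3d$ slabs, hence at most $6d$ highest or lowest cities. Each lies in at most three of the squares $C^*$. This gives the first claim.

For a generic height $y$, let $P(y)$ be the set of abscissas at which $\NN^*$ crosses that height. Then $\int\#P(y)\,dy\le\OPT$. A slab with cities above and below height $y$ contains a point of $P(y)$, since a monotone route between them stays in the slab. Call a dyadic interval \emph{branching} if at least $\delta d/6$ of its $d$ equal parts meet $P(y)$. If a buried square $C$ meets height $y$, then one of the three intervals of length $S$ under $C^*$ is branching. Each interval serves at most three squares in this way.

Fix the residue of $\log_2S$ modulo $\log_2d$. The intervals of these lengths which meet $P(y)$ form a forest with at most $\#P(y)$ leaves. So at most $\#P(y)/(\delta d/6-1)\le12\,\#P(y)/(\delta d)$ of them are branching. Sum over residues and integrate over $y$. \qed

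\medskip
Next we connect this with bundles. Let $B$ be a thin horizontal bundle. A \emph{contact interval} is a dyadic interval $I$ of length $G$, meeting $X$, such that some city is within sup-norm distance $2G$ of $I\times Y$. It is \emph{active} if contact intervals fill at least a proportion $\eps^2$ of every dyadic interval $J\supseteq I$ with $|J|\le L$.

\begin{Lemma}\label{L:active}
The inactive contact intervals of $B$ have total length at most $3\eps^2L$. Suppose the interior of a dyadic square $C$ contains a point of $X\times Y$ over an active interval. If $L\ge\eps S$ and $G\le S/d$, then $C$ is horizontally $d$-crowded.
\end{Lemma}

\noindent{\bf Proof.}
The maximal intervals $J$ witnessing inactivity are disjoint, meet $X$ and have length at most $L$. This gives the first claim. For the second, take $J$ of length $\eps S$ containing the active interval. Its contact intervals have total length at least $\eps^3S$, so they occupy at least $\eps^3d$ slabs. Each of these is within two slabs of a city in $C^*$. \qed

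\section{Sorting the bundles}\label{s:sort}

Put $K_0=2mD^2$. A thin bundle \emph{matches} a dyadic square $C$ if its box meets $C$ and $S/K_0\le g\le S$. By (\ref{disjoint}), $O(K_0)$ bundles match any square.

We discard two further families of bundles.
\begin{itemize}
\item[(D1)] Discard a bundle if its box meets the boundary of a dyadic square with $\eps S>\max(L,g)$. This has probability $O(\eps)$ for each bundle.
\item[(D2)] Discard a thin horizontal bundle $B$ if some thin horizontal bundle $B'$ satisfies $g\ge g'/K_0$, $\ \mathrm{dist}(Y,Y')\le K_0g'$ and $L\le\eps^2K_0^{-2}L'$. By (\ref{disjoint}) each $B'$ accounts for $O(K_0^2)$ bundles, of total weight $O(\eps L')$.
\end{itemize}
After (D2), parallel bundles matching the same square have lengths within a factor $m^2K_0^2=D^{O(1)}$.

Consider a gap between abscissas which carries a vertical link $v$. Consider the horizontal links whose boxes share a horizontal segment with the box of $v$. Each of these spans the gap. If there are more than $m$ of them, call the gap \emph{busy}. Busy gaps have negligible total length. Otherwise the gap is \emph{quiet} for each bundle containing one of these links.

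The \emph{home squares} of a thin bundle are the dyadic squares of side $DG$ meeting its box. By (\ref{disjoint}) a square is home to $O(mD)$ bundles. Given a family $\XX$ of squares, let $E(B,\XX)$ be the part of $X$ covered by the quiet gaps of $B$ and the projections of its home squares in $\XX$.

Call a family of thin bundles \emph{$K$-sparse} if, for each scale $G$, the intervals $X$ of its horizontal members of that scale with $L>Kg$ cover no point more than $K$ times, and likewise for vertical members.

\begin{Lemma}\label{L:sort}
In polynomial time we can discard further bundles of negligible weight, and find an $O_\eps(1)$-sparse family $\Sp$ and a family $\XX$ containing all $D$-exposed and $D^2$-exposed squares, such that:

(a) every square matched by a member of $\Sp$ is in $\XX$;

(b) every remaining thin bundle outside $\Sp$ has $L\ge m^2DG$ and $|E(B,\XX)|\le\eps^2L$.
\end{Lemma}

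\noindent{\bf Proof.}
Call a family of squares \emph{$K$-scattered} if it is the union of a family with at most $K$ members in each column of equal squares and a family with at most $K$ in each row. The exposed squares form an $O_\eps(1)$-scattered family $\XX_0$, by Proposition \ref{P:crowd}.

Suppose $\XX_j$ is $K$-scattered, with $K=O_\eps(1)$. Let $\TT_j$ be the thin bundles which fail the inequalities in (b) for $\XX_j$. Consider its horizontal members of a given scale $G$ with $L\ge4Km^2DG$. The home squares of such a bundle occupy at most two rows, so the second part of $\XX_j$ contributes at most $2KDG\le\eps^2L/2$ to $E(B,\XX_j)$. The rest of $E(B,\XX_j)$ has length at least $\eps^2L/2$, and these remaining sets cover each point $O_\eps(1)$ times.

So for any subfamily, the total length of the intervals $X$ is at most $O_\eps(1)$ times the length of their union. Repeatedly remove a minimal subfamily with the same union. Each round covers every point at most twice, and removes a proportion of the remaining length bounded below in terms of $\eps$. After $O_\eps(1)$ rounds at most a proportion $\eps^2$ is left.

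Let $\Sp_j$ consist of the bundles so removed, over all scales and both directions, together with the members of $\TT_j$ with $L<4Km^2DG$. Then $\Sp_j$ is $O_\eps(1)$-sparse, and $\TT_j\setminus\Sp_j$ has negligible weight.

Form $\XX_{j+1}$ by adding to $\XX_j$ every square matched by a member of $\Sp_j$. Horizontal members with $L=O_\eps(g)$ add $O_\eps(1)$ squares to each row, by (\ref{disjoint}). The other horizontal members add $O_\eps(1)$ squares to each column. Indeed only $O_\eps(1)$ scales can match, and at each scale the intervals have bounded overlap and length at least $S/K_0$. So $\XX_{j+1}$ is $O_\eps(1)$-scattered, with a larger constant.

The families $\TT_j$ increase, so for some $j<m$ the weight of $\TT_{j+1}\setminus\TT_j$ is negligible. Take $\Sp=\Sp_j$ and $\XX=\XX_{j+1}$, and discard $\TT_{j+1}\setminus\Sp_j$. \qed

\medskip
A remaining bundle is \emph{explicit} if it is fat, anchored or in $\Sp$. The others are \emph{labelled}. A \emph{label} specifies a standard route for each link in the bundle, where a link of extent $h$ must jog at one of the offsets $\lfloor i\eps h\rfloor$, $0\le i\le m$. Each bundle has $O_\eps(1)$ possible labels.

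\section{Splitting the problem}\label{s:split}

\subsection{The construction}

A horizontally $D$-buried square $C$ is \emph{safe} if each of the two intervals of length $m^2S$ adjoining its $x$-projection contains the abscissa of a city above $C$ and of a city below $C$. A buried square in the same row, between $2$ and $m^2-1$ places to the right, supplies such cities on the right. Hence
\begin{equation}\label{unsafe}
\mbox{among $m^2$ consecutive squares in a row, at most $4$ are buried and unsafe.}
\end{equation}
The \emph{frame} of a safe square is its boundary, with the horizontal sides extended by $m^2S$ at both ends. From any boundary point, and for each of the four directions, the frame contains a monotone route to an outlet.

Call a dyadic square other than the root \emph{good} if it is $D$-buried and safe in at least one of the horizontal and vertical senses, is $D^2$-buried in neither sense, and is not in $\XX$. A good square is therefore not $D^2$-crowded. By Proposition \ref{P:crowd} and the choice $D=m^{12}$,
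\begin{equation}\label{budget}
m^7\log D\sum_{C\ \mathrm{good}}S \quad\mbox{is negligible.}
\end{equation}
In particular we can afford a frame for each good square.

Let $C$ be a good square or the root. Its \emph{region} is $C$ minus all smaller good squares inside it. It \emph{owns} an explicit bundle if it is the smallest good square or root containing that bundle's box. Given labels, the \emph{subproblem} at $C$ is to choose
\begin{itemize}
\item a standard route for each link in a bundle owned by $C$;
\item for each of the four directions, a light set of edges in that direction with tails in the region. Each requesting city in the region must have an outgoing edge. Each head must be an outlet, lie outside the region, or have an outgoing edge.
\end{itemize}
All edges stay inside the root. The cost is the number of distinct undirected edges used, with two exemptions. Forced segments are free. If $C$ is good, the parts inside $C$ of the routes of labelled bundles matching $C$ are also free.

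Write $f_C(\sigma)$ for the minimum cost under the labelling $\sigma$. Write $c_B(\sigma)$ for the length of the union of the routes of a labelled bundle $B$, excluding forced segments. Put
\[ \Phi(\sigma)=\sum_Bc_B(\sigma)+\sum_Cf_C(\sigma), \]
and let $F$ be the total length of the forced segments.

\begin{Proposition}\label{P:dp}
Each subproblem can be solved exactly in polynomial time.
\end{Proposition}

\begin{Proposition}\label{P:split}
The subproblems are feasible, and $\min_\sigma\Phi(\sigma)$ is at most $\OPT-F$ plus a term of negligible expectation.
\end{Proposition}

\begin{Proposition}\label{P:labels}
In polynomial time we can find a labelling for which $\Phi$ exceeds its minimum by a negligible amount.
\end{Proposition}

\paragraph{Proof of Theorem \ref{T}.}
Take the labelling $\sigma$ from Proposition \ref{P:labels}. Build the forced segments, the frames, routes for the discarded links, the routes given by $\sigma$, and optimal solutions of all the subproblems. Every link has a route. From each request we can follow outgoing edges until we reach an outlet or cross a frame, and the frame leads on to an outlet. So the network is Manhattan by Proposition \ref{P:local}. Its length is at most $F+\Phi(\sigma)$ plus the lengths of the frames and discarded links, and this has expectation at most $(1+O(\eps))\OPT$. \qed

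\paragraph{Proof of Proposition \ref{P:dp}.}
We count the explicit horizontal bundles whose boxes meet a vertical side of a dyadic square. By (D1) they have $\max(L,g)\ge\eps S$. By (\ref{disjoint}), only $O_\eps(1)$ of them have $L=O_\eps(g)$, and this covers the fat ones. The other members of $\Sp$ number $O_\eps(1)$ per scale. The anchored bundles number $O_\eps(1)$ per dyadic range of lengths, by Lemma \ref{L:anchor}.

So $O_\eps(\log N)$ horizontal links are involved. Each crosses the side on its upper level, on its lower level, or not at all. A horizontal side lies in a single gap, so at most one horizontal link crosses it, in one of $O(N)$ positions.

For each dyadic square inside $C$, record which boundary edges are used by each link and by each of the four light sets. There are $N^{O(m)}3^{O_\eps(\log N)}=N^{O_\eps(1)}$ possible records. Apart from lightness, which the records enforce, every constraint can be checked at a single lattice point. In particular a standard route is just a monotone path between the endpoints of its link whose horizontal edges lie on the two levels. So the least cost for a record is obtained by minimizing over consistent records for the four subsquares, counting half of each crossing edge on either side. There are $O(N^2)$ dyadic squares. \qed

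\subsection{The cost of splitting}

\paragraph{Proof of Proposition \ref{P:split}.}
Use the link routes in $\NN^*$ and the access systems of Proposition \ref{P:normal}. Give each access edge to the region containing its tail. This makes every subproblem feasible.

For now let labelled bundles keep their routes in $\NN^*$, as if these were labels. A horizontal edge is charged at most four times: for access systems in two regions, for one horizontal bundle, and for one jog. So it is enough to find a set of negligible expected length, outside which each charged point lies in $\NN^*$ and is charged once. We \emph{excuse} the following points.

\begin{itemize}
\item[(E1)] The exceptional set of Proposition \ref{P:normal}.
\item[(E2)] Jogs of thin bundles, which have length at most $g\le\eps L$ per bundle, and jogs across busy gaps.
\item[(E3)] The routes of a thin bundle over its inactive contact intervals. By Lemma \ref{L:active} these have length $O(\eps L)$.
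\item[(E4)] The routes of a labelled bundle $B$ over $E(B,\XX)$, in home squares which are $D$-buried but unsafe in the direction of $B$, and in home squares which are $D^2$-buried in either sense.

The first two parts have length $O(\eps L)$, by Lemma \ref{L:sort}(b) and (\ref{unsafe}). The third has length $O(m^2DS)$ per square, summed over all bundles. This is negligible in total, by Proposition \ref{P:crowd} with $d=D^2$.
\item[(E5)] For each good square $C$, the edges crossing $\partial C$ and the parts inside $C$ of the following: all jogs; routes of bundles with $g>S$; and, for remaining bundles whose boxes meet $\partial C$, the routes of fat bundles, the anchored sides, and the routes of anchored bundles matching $C$.

The jogs in $C$ have total length at most $2S$, since parallel jogs lie in different gaps. By (\ref{disjoint}) and (D1) there are $O(m^2)$ of the wide or fat bundles. By Lemma \ref{L:anchor}, (D1) and (D2) there are $O(m^6)$ of the anchored sides and $O(m^6\log D)$ of the anchored bundles. A bundle has length $O(mS)$ inside $C$, so (\ref{budget}) applies.
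\end{itemize}

Let $z$ be an unexcused generic point of a horizontal edge, and let $C$ be the square whose region contains it. Any access edge through $z$ is charged to $C$.

Suppose first that $z$ is on a jog. By (E5), $C$ is the root. By (E2) the jog does not belong to a labelled bundle, and its gap is not busy. A labelled horizontal bundle through $z$ would have this gap as a quiet gap, contrary to (E4). Every explicit bundle through $z$ is owned by the root. So $z$ is charged at most once.

Now suppose that $z$ is on no jog and is charged twice. Then it lies on an access edge and on a route of a horizontal bundle $B$. There are two cases.

\emph{$B$ is explicit.} It is not owned by $C$, so $C$ is good and the box of $B$ meets $\partial C$. By (E5), $B$ is thin, $g\le S$, and $z$ is not on an anchored side of $B$. Proposition \ref{P:normal} and (E3) show that $z$ lies over an active interval, and (D1) gives $L\ge\eps S$. If $g<S/K_0$ then $G<S/D^2$, and Lemma \ref{L:active} makes $C$ a $D^2$-crowded square, which is impossible. So $B$ matches $C$. Since $C\notin\XX$ we have $B\notin\Sp$. Therefore $B$ is anchored, and $z$ was excused in (E5).

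\emph{$B$ is labelled.} It has no anchored side, so again $z$ lies over an active interval. By Lemmas \ref{L:active} and \ref{L:sort}(b), the home square $C_0$ containing $z$ is $D$-crowded. By (E4) it is not in $\XX$, so it is $D$-buried. Also by (E4) it is safe and not $D^2$-buried. Thus $C_0$ is good and $C\subseteq C_0$. This gives $S\le DG\le K_0g$, while (E5) gives $g\le S$. So $B$ matches $C$, and $z$ is free in the subproblem at $C$.

Both cases are contradictory, so $z$ is charged at most once.

Finally, move each jog of a labelled bundle to the nearest permitted offset. For a link of extent $h$ it moves at most $2\eps h$. The edges gained or lost have negligible total length, and each changes the cost by $O(1)$. \qed

\section{Choosing the labels}\label{s:labels}

It remains to prove Proposition \ref{P:labels}. We first reduce $\Phi$ to an interaction between rows and columns, then cut this into dense pieces, and finally sample. Each offset below has polynomially many possible values, and we take the one with the least loss.

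The root's term in $\Phi$ is constant. For a good square, $f_C$ depends only on the $O_\eps(1)$ matching bundles, so it can be tabulated. Labels affect only which edges are free, so $f_C$ varies by $O_\eps(S)$. A bundle matches squares of $O_\eps(1)$ sizes, and $O(L/S+1)$ of each size. Consequently \emph{freezing} a bundle at an arbitrary label increases the minimum by $O_\eps(L)$. Choose $\eta>0$, depending only on $\eps$, so small that freezing a proportion $O(\eta)$ of the total length has negligible cost.

\subsection{Rows and columns}

Partition the values of $\log g$ into intervals of length $\eta^{-1}\log K_0$, and freeze the bundles within $\log K_0$ of a division point. For some offset this freezes a proportion $O(\eta)$. Each $f_C$ now involves bundles from only one interval, so we treat each interval separately.

Within one interval all widths, and all sides of matched squares, agree up to a factor $O_\eps(1)$. Lay down a grid of \emph{cells}, each consisting of $\lceil1/\eta\rceil\times\lceil1/\eta\rceil$ dyadic squares of the largest size that these bundles match. Freeze each bundle whose box meets a grid line parallel to it. For some offset this again freezes a proportion $O(\eta)$. Write $u$ for the side of a cell.

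By (\ref{disjoint}), each row of cells contains $O_\eps(1)$ horizontal bundles. Merge those meeting a common cell, transitively, into a single variable, which we call a \emph{row}. Define \emph{columns} likewise. A variable $i$ takes $O_\eps(1)$ values and occupies an interval of $n_i$ cells. Writing $n_*=\sum_in_i$, the quantity $un_*$ is at most $O_\eps(1)$ times the total length of the bundles concerned.

The objective is now a sum of functions of one variable, plus one function $f_{ij}$ for each row $i$ and column $j$ sharing a cell. After subtracting a constant, $0\le f_{ij}=O_\eps(u)$. Deleting such an \emph{interaction} changes the objective by $O_\eps(u)$. So it suffices to attain additive error $O_\eps(\theta un_*)$ for an arbitrarily small constant $\theta$, with the implied constant independent of $\theta$.

\subsection{Dense pieces}

For each column $j$, delete its interactions with its $\lfloor\theta n_j\rfloor$ longest rows. If any interaction remains, let $\ell_j$ be the greatest length $n_i$ of a row still interacting with $j$. Then more than $\theta n_j$ rows of length at least $\ell_j$ cross column $j$.

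For a height $y$, measured in cells, let $M(y)$ be the maximum of $\ell_j$ over such columns covering height $y$, or $0$ if there are none. Cover $\{y:M(y)\ge\ell\}$ by a minimal family of columns with $\ell_j\ge\ell$. No height is covered more than twice, so
\[ \#\{y:M(y)\ge\ell\}\ \le\ \frac2\theta\,\#\{\mbox{rows } i: n_i\ge\ell\}. \]
Summing over $\ell$ gives $\sum_yM(y)\le2n_*/\theta$.

Delete all interactions of each row $i$ whose height $y_i$ satisfies $n_i<\theta^2M(y_i)$. Row $i$ has at most $n_i$ interactions and there are $O_\eps(1)$ rows at each height, so this deletes $O_\eps(\theta n_*)$ interactions. Every surviving interaction has
\[ \theta^2\ell_j\le n_i\le\ell_j . \]

Classify rows by $\log n_i$ and columns by $\log\ell_j$, using a common partition into intervals of length $2\theta^{-1}\log(1/\theta)$. Delete interactions between different classes. For some offset there are $O(\theta n_*)$ of these.

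In a class whose longest row has $\ell$ cells, cut the plane into vertical bands $\lceil\ell/\theta\rceil$ cells wide. Delete the interactions of rows which cross a cut. For suitable offsets there are again $O(\theta n_*)$ of these in total.

The objective has now fallen into independent pieces. Variables with no interactions are optimized directly. Any other piece, with $a$ rows and $b$ columns, lies in one band of one class. So $b=O_{\eps,\theta}(\ell)$, while $\ell=O_\theta(n_i)$ for each of its rows. Hence
\begin{equation}\label{dense}
ab=O_{\eps,\theta}\Big(\sum_{\mathrm{rows}\ i\ \mathrm{of\ the\ piece}}n_i\Big).
\end{equation}

\subsection{Sampling}

Fix optimal values for one piece, and let $\sigma_i^*$ be those of its rows. Draw $\rho$ rows uniformly with replacement. For each column $j$ and each value $\tau$, estimate $\sum_if_{ij}(\sigma_i^*,\tau)$ by $a/\rho$ times the sum over the sample, taking absent interactions as zero. The mean absolute error is $O_\eps(au/\sqrt\rho)$.

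Give each column the value minimizing this estimate plus its one-variable term. Since a column has $O_\eps(1)$ values, the expected total loss, with the rows held at $\sigma^*$, is $O_\eps(abu/\sqrt\rho)$. Then give each row its best value for these columns, which can only help.

The algorithm tries all $a^\rho$ samples and all values of the sampled rows, and keeps the best result. By (\ref{dense}), a large enough constant $\rho=\rho(\eps,\theta)$ makes the total error over all pieces at most $\theta un_*$. This proves Proposition \ref{P:labels}, and with it Theorem \ref{T}. \qed

\subsection{Other demand sets}

In the generalized problem only specified pairs of cities need monotone routes, and an $O(\log n)$ approximation is known \cite{DFKSVW}. Our argument does not cover it. Both the bound on the total weight of links and Proposition \ref{P:crowd} use the requirement that every pair be connected.

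\end{document}
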